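# Fast Pre-relaxed Block Jacobi Sampler for Log-concave Distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Gibbs-type samplers for distributions whose potential is a convex quadratic plus a block-separable convex function, which may be nonsmooth and may encode constraints. The known dimension-free bounds for these samplers are linear in the condition number $\kappa$, and it has been open whether a square-root speedup is possible beyond the Gaussian case. We turn the pre-relaxed block Jacobi method of Lee and Park into an exact Markov chain and give it momentum by overrelaxation. From any starting point, the relative entropy decays geometrically with halving time $O(\sqrt{\kappa\log\kappa})$, where the implied constant is absolute. Without strong convexity, accuracy $\varepsilon$ takes $O(\varepsilon^{-1/2}\log(1/\varepsilon))$ iterations instead of $O(1/\varepsilon)$. A special case is an accelerated proximal sampler. For truncated Gaussians, the Bayesian lasso, and other coordinate-separable targets, one sample costs $\sqrt\kappa$ matrix–vector products up to logarithmic factors, which is optimal in high dimension.

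## 1. Introduction

High-dimensional distributions in imaging, statistics, and lattice field theory are often sampled by splitting the variables into blocks and updating each block from a local distribution. Such samplers have no discretization bias, treat constraints exactly, and parallelize well. Their weakness is that they move like a random walk when the target is ill-conditioned.

We consider targets of the form

$$\pi(dx)\propto e^{-F(x)-g(x)}\,dx,\qquad F(x)=\tfrac12\langle x,Ax\rangle,\qquad g(x)=\sum_k g_k(x_k),\tag{1.1}$$

where $x=(x_k)\in\mathbb R^d$ is split into blocks, $A\succeq0$, and each $g_k$ is convex and may take the value $+\infty$. Linear terms are included in $g$. Scalar blocks give truncated Gaussians and the Bayesian lasso. A single block and $A=0$ give every log-concave distribution.

Unaccelerated samplers are well understood. Ascolani, Lavenant, and Zanella [5] proved that the random-scan Gibbs sampler halves the relative entropy in $O(\kappa)$ sweeps, independently of the dimension. For the proximal sampler [19], Chen, Chewi, Salim, and Wibisono [12] proved the corresponding bound and an $O(1/n)$ rate under mere log-concavity. They asked whether it has an accelerated version. For Gaussian targets, acceleration is possible by overrelaxation [1] and by Chebyshev iteration [15]. Neal [23] extended overrelaxation to general conditionals, but the Gaussian analysis rests on linearity and does not extend with it.

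A related line of work concerns kinetic dynamics in continuous time. There the square-root speedup was proved in $L^2$ in [10, 14] and in relative entropy by Lu [20]. The resulting discrete-time algorithms require smoothness and pay a power of the dimension [3, 11]. For example, the proximal bouncy particle sampler [11] uses $\tilde O(\sqrt\kappa\,d^{1/4})$ gradients from a warm start. We know of no accelerated, dimension-free entropy bound for a Gibbs-type sampler of (1.1), even for truncated Gaussians.

In this paper we prove such a bound. We start from the idea that Lee and Park [18] used for total variation minimization. They moved the relaxation of a block Jacobi method inside the local problems. This *pre-relaxation* makes the parallel iteration a forward-backward step in a block-diagonal metric, to which momentum [8] can be added. In sampling, the same step reduces any number of coupled blocks to a two-block Gibbs sampler. Extrapolation as in [8] would change the stationary distribution, so we supply the momentum by overrelaxation.

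The halving time then drops from $O(\kappa)$ to $O(\sqrt{\kappa\log\kappa})$ (Theorem 3.7). In the merely log-concave case, $O(1/n)$ improves to $O(\log^2n/n^2)$ (Theorem 3.9). No smoothness of $g$ and no warm start are needed. This answers the question of [12] when the local sampler is given as the transport map of Section 4. For scalar blocks, that map is ordinary inversion of the distribution function.

The proof compares a second difference of transport costs with a conditional entropy, an idea that appears in continuous time in [20]. The new ingredients are a two-point inequality for the local maps, which makes the comparison valid at a finite step size, and a multiscale family of Moreau envelopes of the entropy.

Section 2 fixes the setting. Section 3 presents the samplers and their convergence rates. Section 4 constructs the local maps, and Section 5 gives applications. Section 6 contains concluding remarks.

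## 2. Preliminaries

This section collects standard facts on entropy and transport, and then introduces the block decomposition. Table 1 lists the main notation.

| notation | description | section |
|---|---|---|
| $W$, $\mathcal N$ | quadratic Wasserstein distance, standard Gaussian law | 2.1 |
| $T(\kappa)$ | Talagrand inequality with constant $\kappa$ | 2.1 |
| $P_y^g$, $\Phi_y^g$, $R_y^g$ | local distribution, transport map, overrelaxation | 2.2 |
| $\gamma$, $\omega=1-\gamma$ | friction, momentum | 2.2 |
| $\Pi$, $P$, $\mathcal E$ | two-block law, its conditionals, marginal entropy | 2.2 |
| $\Delta(\nu)$ | $\mathcal E(\nu)-\mathcal E(\nu P)$ | 3.1 |
| $H_n$, $K_n$ | joint and conditional entropies of the chain | 3.2 |
| $Q_s$ | Moreau envelope of $s\mathcal E$ | 3.2 |

*Table 1. Notation.*

### 2.1. Entropy and transport

Let $\mathcal P_2$ be the set of laws with finite second moment. It contains all log-concave laws. Convex functions are assumed lower semicontinuous and finite on some open set. A law $\pi$ satisfies $T(\kappa)$ if

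$$W^2(\nu,\pi)\le2\kappa\,\mathrm{KL}(\nu|\pi)\qquad\text{for all }\nu .$$

We use the chain rule, the data processing inequality, and the following facts.

**(F1)** Marginals of log-concave densities are log-concave. If $V-|x|^2/(2\kappa)$ is convex, the law proportional to $e^{-V}$ has covariance at most $\kappa I$ [9] and satisfies $T(\kappa)$. Products of laws satisfying $T(\kappa)$ satisfy $T(\kappa)$, and their images under $L$-Lipschitz maps satisfy $T(L^2\kappa)$ [16].

**(F2)** Let $\pi$ be log-concave, $\nu,\nu'\in\mathcal P_2$, and $\theta\in[0,1]$. There is a law $\nu^\theta$ with $W(\nu,\nu^\theta)=\theta W(\nu,\nu')$ and [4, Section 9.4]

$$\mathrm{KL}(\nu^\theta|\pi)\le(1-\theta)\mathrm{KL}(\nu|\pi)+\theta\,\mathrm{KL}(\nu'|\pi).$$

**(F3)** Let $\eta\sim\mathcal N$ be independent of $\zeta$, and let $0\le\omega<1$. The Gaussian logarithmic Sobolev inequality gives [7, Chapter 5]

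$$\mathrm{KL}\big(\mathrm{law}(-\omega\zeta+\sqrt{1-\omega^2}\,\eta)\,\big|\,\mathcal N\big)\le\omega^2\,\mathrm{KL}(\mathrm{law}(\zeta)|\mathcal N).$$

**(F4)** The Donsker–Varadhan formula states that $\mathrm{KL}(\nu|\pi)=\sup_\varphi\{\int\varphi\,d\nu-\log\int e^\varphi d\pi\}$, with $\varphi$ bounded and measurable.

### 2.2. Block decomposition setting

Choose a positive definite block-diagonal matrix $M\succeq A$. Suppose, for example, that the blocks have $N_c$ colors and that $A$ does not couple blocks of the same color. If $x^c$ denotes the part of $x$ with color $c$, then $\langle x,Ax\rangle\le N_c\sum_c\langle x^c,Ax^c\rangle$. Thus, when the diagonal blocks of $A$ are invertible, we may take

$$M=N_c\operatorname{diag}(A_{kk}).\tag{2.1}$$

This is the pre-relaxed metric of [18]. Any multiple $M=\beta I\succeq A$ with $\beta>0$ is also allowed. The substitution $x\mapsto M^{1/2}x$ preserves the form (1.1), so from now on

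$$M=I,\qquad 0\preceq A\preceq I.$$

The *condition number* is any $\kappa\ge1$ for which $\pi$ satisfies $T(\kappa)$ in these variables. By (F1), it suffices that $F+g$ be $1/\kappa$-strongly convex.

For a convex function $g$ and a center $y$, define the local distribution

$$P_y^g(dx)\propto\exp\big(-g(x)-\tfrac12|x-y|^2\big)\,dx .$$

The following proposition is proved in Section 4.

**Proposition 2.1.** *For every convex $g$, there are maps $\Phi_y=\Phi^g_y$ pushing $\mathcal N$ forward to $P^g_y$ such that*

$$|\Phi_y(\zeta)-\Phi_{y'}(\zeta')|^2\le|y-y'|^2+2\langle y-y',\zeta-\zeta'\rangle+2|\zeta-\zeta'|^2\tag{2.2}$$

*for all $y,y',\zeta,\zeta'$. They act blockwise if $g$ is block-separable. In dimension one they are the monotone rearrangements, and $\Phi^0_y(\zeta)=y+\zeta$ in every dimension.*

Fix $\gamma\in(0,1]$ and put $\omega=1-\gamma$. To *overrelax* a point $x$, first lift it to $\zeta=\Phi_y^{-1}(x)$. If $\Phi_y$ is not injective, draw $\zeta$ from $\mathcal N$ conditioned on $\Phi_y(\zeta)=x$. Then return

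$$R_y^g(x)=\Phi_y\big(-\omega\zeta+\sqrt{1-\omega^2}\,\eta\big),\qquad\eta\sim\mathcal N\text{ independent}.$$

This is Adler's update [1] in Gaussian coordinates; compare [23]. For $\gamma=1$, it is a fresh draw from $P_y^g$. If $x$ has law $fP^g_y$, its lift has law $(f\circ\Phi_y)\mathcal N$. Hence

$$\mathrm{KL}(\mathrm{law}(\zeta)|\mathcal N)=\mathrm{KL}(\mathrm{law}(x)|P^g_y).\tag{2.3}$$

The analysis applies to every probability measure of the form

$$\Pi(du,dv)\propto\exp\big(-g^0(u)-g^1(v)-\tfrac12|u|^2-\tfrac12|v|^2+\langle v,Bu\rangle\big)\,du\,dv,\tag{2.4}$$

where $g^0,g^1$ are convex and $\|B\|\le1$. This measure is log-concave, and so are its marginals $\pi_0,\pi_1$. Its conditionals are

$$P(u,\cdot)=P^{g^1}_{Bu},\qquad P(v,\cdot)=P^{g^0}_{B^Tv}.$$

We use the same letter $P$ in both directions, so $\pi_0P=\pi_1$ and $\pi_1P=\pi_0$. For a law $\nu$ on either factor, $\mathcal E(\nu)$ is its relative entropy with respect to the marginal on that factor. If $U$ and $V$ take values in opposite factors, we write

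$$K(V|U)=\mathbb E\,\mathrm{KL}\big(\mathrm{law}(V|U)\,\big|\,P(U,\cdot)\big).$$

Pre-relaxation brings (1.1) into this form.

**Lemma 2.2.** *Let $B^TB=I-A$, $g^0=g$, and $g^1=0$. Then $\pi_0=\pi$. If $\pi$ satisfies $T(\kappa)$, both marginals satisfy $T(\kappa+1)$.*

*Proof.* The exponent in (2.4) equals $-F(u)-g(u)-\frac12|v-Bu|^2$. Hence $u\sim\pi$ and $v=Bu+\eta$ with an independent $\eta\sim\mathcal N$. The law of $(u/\sqrt\kappa,\eta)$ satisfies $T(1)$, and $v$ is a $\sqrt{\kappa+1}$-Lipschitz function of this pair. Apply (F1). ∎

Gaussian auxiliary variables of this kind were used in [21, 22].

## 3. Block Jacobi samplers

We first prove a descent lemma for the sampler without momentum. We then add momentum and derive the accelerated rates. All lemmas in this section hold for the general law (2.4). The vectors $\eta_n\sim\mathcal N$ are independent.

### 3.1. Pre-relaxed block Jacobi sampler

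The Gibbs sampler for the law in Lemma 2.2, written in terms of $y=B^Tv$, is as follows.

> **Algorithm 1. Pre-relaxed block Jacobi sampler**
>
> Choose $x^{(0)}$. For $n=0,1,2,\dots$:
>
> 1. $y^{(n)}=x^{(n)}-\nabla F(x^{(n)})+B^T\eta_n$.
> 2. Draw $x^{(n+1)}_k\sim P^{g_k}_{y_k^{(n)}}$ for all $k$ in parallel.

If we omit the noise and replace each local distribution by its mode, we obtain the forward-backward iteration of [18, Section 3.2].

The next lemma is the counterpart of the descent inequality for that iteration. Its proof uses a Harnack inequality in the sense of Wang [24].

**Lemma 3.1.** *Let $U\sim\mu$ and $V\sim\sigma$ take values in opposite factors. For every law $\nu$ on the factor of $U$,*

$$\mathcal E(\sigma)\le\mathcal E(\nu)+W^2(\mu,\nu)+2K(V|U).$$

*Proof.* Let $g$ be the convex function on the factor of $V$, and put

$$\Lambda(y)=\log\int e^{\langle y,x\rangle-|x|^2/2-g(x)}dx .$$

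By (F1), $\nabla^2\Lambda\preceq I$. Therefore

$$\int\Big(\frac{dP^g_y}{dP^g_{y'}}\Big)^2dP^g_{y'}=e^{\Lambda(2y-y')-2\Lambda(y)+\Lambda(y')}\le e^{|y-y'|^2}.$$

Let $\varphi$ be bounded and normalized so that $e^\varphi$ has mean one under the marginal of $\Pi$ on the factor of $V$. Since $\|B\|\le1$, the Cauchy–Schwarz inequality gives

$$2\log Pe^{\varphi/2}(u)\le\log Pe^{\varphi}(u')+|u-u'|^2 .$$

Couple $U'\sim\nu$ optimally with $U$. Applying (F4) conditionally on $U$, we get

$$\mathbb E\varphi(V)\le2K(V|U)+2\,\mathbb E\log Pe^{\varphi/2}(U)\le2K(V|U)+W^2(\mu,\nu)+\mathbb E\log Pe^\varphi(U').$$

The function $Pe^\varphi$ has mean one under the other marginal. By (F4), the last term is at most $\mathcal E(\nu)$. Take the supremum over $\varphi$. ∎

Write $\Delta(\nu)=\mathcal E(\nu)-\mathcal E(\nu P)\ge0$ for the entropy removed by one exact conditional update.

**Corollary 3.2.** *If $\nu,\nu'\in\mathcal P_2$ are laws of finite entropy on the same factor and $0<\theta\le1$, then*

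$$\mathcal E(\nu)-\mathcal E(\nu')\le\theta^{-1}\Delta(\nu)+\theta\,W^2(\nu,\nu').\tag{3.1}$$

*If the marginal on that factor satisfies $T(\kappa)$ with $\kappa\ge1$, then*

$$\mathcal E(\nu)\le8\kappa\,\Delta(\nu).\tag{3.2}$$

*Proof.* Apply Lemma 3.1 to $U\sim\nu$ and $V\sim P(U,\cdot)$, comparing with the law $\nu^\theta$ from (F2). This gives

$$\mathcal E(\nu P)\le(1-\theta)\mathcal E(\nu)+\theta\mathcal E(\nu')+\theta^2W^2(\nu,\nu'),$$

which is (3.1). For (3.2), let $\nu'$ be the marginal and take $\theta=1/(4\kappa)$. ∎

Inequality (3.2) gives the familiar $O(\kappa)$ halving time for Algorithm 1; compare [5, 12].

### 3.2. Fast pre-relaxed block Jacobi sampler

We now overrelax both updates. In the general setting (2.4), let $X_0$ take values in the first factor, with law in $\mathcal P_2$. Draw $X_1\sim P(X_0,\cdot)$ and $X_2\sim P(X_1,\cdot)$. For $n\ge2$, set

$$X_{n+1}=\begin{cases}R^{g^1}_{BX_n}(X_{n-1})&\text{if $n$ is even},\\[2pt] R^{g^0}_{B^TX_n}(X_{n-1})&\text{if $n$ is odd}.\end{cases}\tag{3.3}$$

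One *iteration* consists of two steps of (3.3). In the setting of Lemma 2.2, the variables $x^{(n)}=X_{2n}$ and $y^{(n)}=B^TX_{2n+1}$ evolve as follows.

> **Algorithm 2. Fast pre-relaxed block Jacobi sampler**
>
> Choose $x^{(0)}$, and compute $y^{(0)},x^{(1)}$ by Algorithm 1. For $n=1,2,\dots$:
>
> 1. $q^{(n)}=x^{(n)}-\nabla F(x^{(n)})$.
> 2. $y^{(n)}=q^{(n)}+\omega\,(q^{(n)}-y^{(n-1)})+\sqrt{1-\omega^2}\,B^T\eta_n$.
> 3. $x_k^{(n+1)}=R^{g_k}_{y_k^{(n)}}(x_k^{(n)})$ for all $k$ in parallel.

Let $\mu_n=\mathrm{law}(X_n)$ and $W_0=W(\mu_0,\pi_0)$. For $n\ge2$, let $H_n$ be the relative entropy of the joint law of $X_{n-1}$ and $X_n$ with respect to $\Pi$, and let $K_n=K(X_{n-1}|X_n)$. By the chain rule,

$$H_n=\mathcal E(\mu_n)+K_n=\mathcal E(\mu_{n-1})+K(X_n|X_{n-1}).\tag{3.4}$$

**Lemma 3.3.** *We have $H_2\le W_0^2$ and $K(X_{n+1}|X_n)\le\omega^2K_n$ for $n\ge2$. The sequence $H_n$ is nonincreasing, and*

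$$\sum_{n\ge m}K_n\le H_m/\gamma,\qquad m\ge2.\tag{3.5}$$

*Proof.* By (3.4), $H_2=\mathcal E(\mu_0P)$, which is at most $W_0^2$ by Lemma 3.1 with $\nu=\pi_0$. The second claim follows from (2.3), (F3), and data processing, applied conditionally on $X_n$. Consequently,

$$H_n-H_{n+1}=K_n-K(X_{n+1}|X_n)\ge(1-\omega^2)K_n\ge\gamma K_n .$$

Summation gives (3.5). ∎

The same argument shows that (3.3) leaves $\Pi$ invariant. It remains to show that the conditional entropies $K_n$ cannot stay small while $H_n$ is large. Momentum enters through the three-term inequality (3.7) below.

**Lemma 3.4.** *Let $U\sim\mu$ and $V\sim\sigma$ take values in opposite factors, and let $\mu,\nu\in\mathcal P_2$ be laws on the same factor. Then*

$$W(\sigma,\nu P)\le W(\mu,\nu)+2\sqrt{K(V|U)}.\tag{3.6}$$

*In particular, every $\mu_n$ belongs to $\mathcal P_2$. Moreover, for $n\ge2$ and $\nu\in\mathcal P_2$ on the factor of $X_n$,*

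$$W^2(\mu_{n+1},\nu P)+\omega W^2(\mu_{n-1},\nu P)\le(1+\omega)\big(W^2(\mu_n,\nu)+4K_n\big).\tag{3.7}$$

*Proof.* Let $y$ be the center of $P(U,\cdot)$, namely $BU$ or $B^TU$. Lift $V$ to $\zeta$, so that $V=\Phi_y(\zeta)$. By (2.3) and the inequality $T(1)$ for $\mathcal N$, we can couple $\zeta$ with a vector $\zeta'$ whose conditional law given $U$ is $\mathcal N$, in such a way that

$$e=\zeta-\zeta'\quad\text{satisfies}\quad\mathbb E|e|^2\le2K(V|U).$$

Let $U'\sim\nu$ be optimally coupled with $U$ and conditionally independent of $(\zeta,\zeta')$ given $U$. Let $y'$ be the center of $P(U',\cdot)$, and put $\delta=y-y'$. Then $\mathbb E|\delta|^2\le W^2(\mu,\nu)$.

Since $\zeta'$ is independent of $(U,U')$, the vector $V'=\Phi_{y'}(\zeta')$ has law $\nu P$. By (2.2),

$$|V-V'|^2\le|\delta|^2+2\langle\delta,e\rangle+2|e|^2.\tag{3.8}$$

Taking expectations and using the Cauchy–Schwarz inequality proves (3.6). Choosing the marginals of $\Pi$ for $\nu$ shows inductively that $\mu_n\in\mathcal P_2$.

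Now take $(U,V)=(X_n,X_{n-1})$. With one independent $\eta\sim\mathcal N$, define

$$V_+=\Phi_y\big(-\omega\zeta+\sqrt{1-\omega^2}\,\eta\big),\qquad V'_+=\Phi_{y'}\big(-\omega\zeta'+\sqrt{1-\omega^2}\,\eta\big).$$

Their laws are $\mu_{n+1}$ and $\nu P$. Again by (2.2),

$$|V_+-V_+'|^2\le|\delta|^2-2\omega\langle\delta,e\rangle+2\omega^2|e|^2 .$$

Adding $\omega$ times (3.8) cancels the inner products and leaves $(1+\omega)(|\delta|^2+2\omega|e|^2)$ on the right. Taking expectations gives (3.7). ∎

For $s>0$ and $\mu\in\mathcal P_2$, define the Moreau envelope

$$Q_s(\mu)=\min_\nu\big\{s\,\mathcal E(\nu)+W^2(\mu,\nu)\big\}.$$

The minimum is attained in $\mathcal P_2$, because sublevel sets of $\mathcal E$ are weakly compact and both terms are weakly lower semicontinuous. Clearly $Q_s(\mu)\le s\mathcal E(\mu)$.

**Lemma 3.5.** *Let $0<s\le\gamma^{-2}$, and let $\nu_n$ be any minimizer for $Q_s(\mu_n)$. Then*

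$$\sum_{n\ge m}s\,\Delta(\nu_n)\le14H_m/\gamma,\qquad m\ge2 .$$

*Proof.* Write $a_n=Q_s(\mu_n)$ and $c_n=a_n-\omega a_{n-1}$. Use $\nu_nP$ as a competitor for both $a_{n+1}$ and $a_{n-1}$. By (3.7),

$$a_{n+1}+\omega a_{n-1}\le(1+\omega)\big(a_n-s\Delta(\nu_n)+4K_n\big).$$

Equivalently,

$$s\Delta(\nu_n)\le4K_n+\frac{c_n-c_{n+1}}{1+\omega}.\tag{3.9}$$

Next we bound $c_n$. By (3.6) and data processing,

$$a_{n-1}\le s\mathcal E(\nu_n)+\big(W(\mu_n,\nu_n)+2\sqrt{H_n}\big)^2\le\big(\sqrt{a_n}+2\sqrt{H_n}\big)^2 .$$

Both conditional entropies in (3.4) are at most $H_n$, so the same bound holds with $a_n$ and $a_{n-1}$ exchanged. Since $a_n,a_{n-1}\le sH_n$, it follows that $|a_n-a_{n-1}|\le4\sqrt s\,H_n$. Hence

$$|c_n|\le(4\sqrt s+\gamma s)H_n\le5H_n/\gamma .$$

Sum (3.9) and use (3.5). ∎

A single envelope does not control the entropy. The next lemma shows that a geometric sequence of scales does.

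**Lemma 3.6.** *Let $\mu\in\mathcal P_2$ have finite entropy. For $0\le j\le J$, let $s_j=4^{j-1}$ and let $\nu_j$ be a minimizer for $Q_{s_j}(\mu)$. Then*

$$\mathcal E(\nu_0)+W^2(\mu,\nu_0)\le\tfrac12\mathcal E(\mu)+48\sum_{j<J}s_j\Delta(\nu_j)+\mathcal E(\nu_J).$$

*Proof.* Put $w_j=W(\mu,\nu_j)/\sqrt{s_j}$ and $b_j=\mathcal E(\nu_j)+w_j^2$. Using $\nu_j$ as a competitor at scale $s_{j+1}$ gives $b_{j+1}\le b_j-\frac34w_j^2$. Since $w_J^2\le b_J$ and $b_0\le\mathcal E(\mu)$, we obtain

$$\sum_{j=0}^Jw_j^2\le\tfrac43\mathcal E(\mu).$$

The triangle inequality gives $W(\nu_j,\nu_{j+1})\le\sqrt{s_j}\,(w_j+2w_{j+1})$. Thus (3.1), with $\theta=1/(48s_j)\le1$, yields

$$\mathcal E(\nu_j)-\mathcal E(\nu_{j+1})\le48s_j\Delta(\nu_j)+\tfrac1{48}(w_j+2w_{j+1})^2 .$$

Over $j<J$, the last terms sum to at most $\frac9{48}\sum_jw_j^2\le\frac14\mathcal E(\mu)$. Finally, $W^2(\mu,\nu_0)\le Q_{1/4}(\mu)\le\frac14\mathcal E(\mu)$. Adding these estimates proves the lemma. ∎

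We can now prove the main result.

**Theorem 3.7.** *Suppose that both marginals of $\Pi$ satisfy $T(\kappa)$, with $\kappa\ge1$. For $\gamma\in(0,1]$, put*

$$J=1+\lfloor\log_2(1/\gamma)\rfloor,\qquad n_\gamma=\big\lceil1350\,(J/\gamma+\kappa\gamma)\big\rceil .$$

*Then the chain (3.3) satisfies*

$$\mathrm{KL}(\mu_{2n}|\pi_0)\le H_{2n}\le2^{-\lfloor(n-1)/n_\gamma\rfloor}\,W_0^2,\qquad n\ge1 .$$

*For $\gamma=\sqrt{\log(e\kappa)/\kappa}$, we have $n_\gamma\le\lceil2700\sqrt{\kappa\log(e\kappa)}\,\rceil$.*

*Proof.* The choice of $J$ gives $\fr14\gamma^{-2}<s_J\le\gamma^{-2}$. Let $\nu_{n,j}$ be a minimizer for $Q_{s_j}(\mu_n)$. Apply Lemma 3.1 to $(U,V)=(X_n,X_{n+1})$. Together with (3.4) and Lemma 3.3, it gives

$$H_{n+1}\le K_{n+1}+2K_n+\mathcal E(\nu_{n,0})+W^2(\mu_n,\nu_{n,0}).$$

Insert Lemma 3.6 and absorb the term $\frac12\mathcal E(\mu_n)\le\frac12H_{n+1}$. We obtain

$$H_{n+1}\le2K_{n+1}+4K_n+96\sum_{j<J}s_j\Delta(\nu_{n,j})+2\mathcal E(\nu_{n,J}).$$

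Sum over $m\le n<m+N$. By monotonicity, (3.5), and Lemma 3.5,

$$NH_{m+N}\le\frac{1350J}{\gamma}H_m+2\sum_{n=m}^{m+N-1}\mathcal E(\nu_{n,J}).\tag{3.10}$$

Lemma 3.5 at the largest scale also gives

$$\sum_{n\ge m}\Delta(\nu_{n,J})\le56\gamma H_m.\tag{3.11}$$

So far we have not used $T(\kappa)$. By (3.2) and (3.11), the last term in (3.10) is at most $896\kappa\gamma H_m$. Hence $NH_{m+N}\le n_\gamma H_m$, and $N=2n_\gamma$ gives $H_{m+2n_\gamma}\le H_m/2$. Iterate this from $H_2\le W_0^2$.

For the last assertion, note that the stated $\gamma$ is at most one and that $J\le1+\frac12\log_2\kappa\le\log(e\kappa)$. ∎

**Corollary 3.8.** *Let the target (1.1) have condition number $\kappa$, and let $0<\varepsilon\le W_0^2/2$. Use the value of $\gamma$ from Theorem 3.7 with $\kappa+1$ in place of $\kappa$. Then Algorithm 2 reaches $\mathrm{KL}(\mathrm{law}(x^{(n)})|\pi)\le\varepsilon$ after*

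$$n=O\Big(\sqrt{\kappa\log(2\kappa)}\;\log\frac{W_0^2}{\varepsilon}\Big)$$

*iterations. The implied constant is absolute.*

*Proof.* Combine Lemma 2.2 and Theorem 3.7. ∎

When no condition number is available, we decrease the friction in stages.

**Theorem 3.9.** *There is an absolute constant $C$ with the following property. Let $\Pi$ be any law of the form (2.4), and let $L\ge1$ be an integer. After drawing $X_2$, perform stages $i=0,\dots,L-1$, where stage $i$ consists of $\lceil CL2^{i/2}\rceil$ iterations with*

$$\gamma_i=\min\{1,L2^{-i/2}\}.$$

*The final joint entropy is at most $2^{-L}W_0^2$. In particular, for $0<\varepsilon\le W_0^2/2$, accuracy $\varepsilon$ takes $O\big(W_0\,\varepsilon^{-1/2}\log(W_0^2/\varepsilon)\big)$ iterations.*

*Proof.* Let $r_n$ be the distance from $\mu_n$ to the corresponding marginal of $\Pi$. We prove by induction that, if stage $i$ begins at index $m$, then

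$$H_m\le h:=2^{-i}W_0^2,\qquad r_{m-1},r_m\le R:=(1+3i/L)W_0 .$$

For $i=0$ this follows from Lemma 3.3 and (3.6). The preceding estimates apply from index $m$ to the chain continued with the constant friction $\gamma=\gamma_i$.

We first control the distances. If $\gamma=1$, then $r_n$ is nonincreasing for $n\ge m$ by (3.6). Otherwise, (3.7) with $\nu$ equal to the marginal gives

$$r_{n+1}^2-\omega r_n^2\le r_n^2-\omega r_{n-1}^2+8K_n .$$

By (3.6), $|r_m^2-r_{m-1}^2|\le4R\sqrt h$. Using (3.5), we obtain for $n\ge m$

$$r_n^2-\omega r_{n-1}^2\le\gamma R^2+4R\sqrt h+8h/\gamma\le\gamma\big(R+3\sqrt h/\gamma\big)^2 .$$

Induction on $n$ gives $r_n\le R+3\sqrt h/\gamma=R+3W_0/L\le4W_0$.

We next control the entropy. The marginal is a competitor for $Q_{s_J}(\mu_n)$, so $W(\mu_n,\nu_{n,J})\le r_n$. Thus $\nu_{n,J}$ lies within distance $8W_0$ of the marginal. By (3.1) with $\theta=2^{-i-9}$,

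$$\mathcal E(\nu_{n,J})\le2^{i+9}\Delta(\nu_{n,J})+h/8 .$$

Now (3.10) and (3.11) give

$$H_{m+N}\le\frac h4+\frac hN\Big(\frac{1350J}{\gamma}+56\cdot2^{i+10}\gamma\Big).$$

Since $J\le L$ and $2^{-i/2}\le\gamma\le L2^{-i/2}$, the bracket is at most $6\cdot10^4L2^{i/2}$. With $C=1.2\cdot10^5$, the stage therefore ends with entropy at most $h/2$. This closes the induction. The total number of iterations is $O(L2^{L/2})$. ∎

**Remark 3.10.** Take a single block, $A=0$, and $M=I/\tau$. Algorithm 1 is then the proximal sampler with step size $\tau$ [19]. For an $\alpha$-strongly log-concave target, we may take $\kappa=1+1/(\alpha\tau)$. Corollary 3.8 and Theorem 3.9 replace the $O(\kappa)$ and $O(1/\varepsilon)$ iteration counts of [12] by their square roots, up to logarithms.

## 4. Local problems

In this section we construct the local maps and describe the remaining operations of Algorithm 2. We use the heat flow transport of Kim and Milman [17]. What is needed beyond their contraction property is the joint dependence on $y$ and $\zeta$ in (2.2).

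*Proof of Proposition 2.1.* For $0\le r<1$, put $\sigma_r^2=1-r^2$. Let $m_r(c)$ be the mean of the law proportional to $\exp(-g(x)-|x-c|^2/(2\sigma_r^2))$, and define

$$b_r(c)=\frac{c-m_r(c)}{\sigma_r^2}.$$

The Jacobian of $m_r$ is the covariance of that law divided by $\sigma_r^2$. By (F1), $\nabla b_r$ is symmetric and $0\preceq\nabla b_r\preceq\sigma_r^{-2}I$. Integrating along a segment gives

$$\sigma_r^2\,|b_r(c)-b_r(c')|^2\le\langle b_r(c)-b_r(c'),c-c'\rangle.\tag{4.1}$$

Define

$$\Phi_y(\zeta)=y+\lim_{r\uparrow1}w(r),\qquad\text{where}\quad\dot w=-b_r(y+rw),\quad w(0)=\zeta.\tag{4.2}$$

The vector field is Lipschitz in $w$, uniformly on compact subintervals of $[0,1)$.

We first identify the limit. Let $X\sim P^g_y$ and $\xi\sim\mathcal N$ be independent, and put $Z_r=r(X-y)+\sigma_r\xi$. Completing the square shows that $\mathbb E[X|Z_r=w]=m_r(y+rw)$. Also,

$$\dot Z_r=X-y-\frac r{\sigma_r}\xi=\frac{X-y-rZ_r}{\sigma_r^2}.$$

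Hence $\mathbb E[\dot Z_r|Z_r=w]=-b_r(y+rw)$. The law of $Z_r$ therefore solves the continuity equation for (4.2). By uniqueness [4, Section 8.1], $w(r)$ has the law of $Z_r$ when $\zeta\sim\mathcal N$. Moreover,

$$\mathbb E\int_0^1|\dot w|\,dr\le\int_0^1\mathbb E|\dot Z_r|\,dr<\infty ,$$

so the limit exists for almost every $\zeta$. For fixed $y$, the maps $\zeta\mapsto w(r)$ are nonexpansive by (4.1), so it exists for every $\zeta$. Since $Z_1=X-y$, the map $\Phi_y$ pushes $\mathcal N$ to $P^g_y$.

Now let $w'$ be the solution for $(y',\zeta')$. Put $\delta=y-y'$, $e=\zeta-\zeta'$, $a=w-w'$, and

$$D(r)=-\int_0^r\langle\dot a(t),\delta+ta(t)\rangle\,dt .$$

By (4.1), $D$ is nondecreasing and $D(r)\ge\int_0^r\sigma_t^2|\dot a|^2dt$. The Cauchy–Schwarz inequality gives $|a(r)-e|^2\le\operatorname{artanh}(r)\,D(r)$. Since $\int_0^1\operatorname{artanh}t\,dt=\log2<1$,

$$\int_0^r|a|^2dt\le2|e|^2+2D(r).\tag{4.3}$$

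On the other hand,

$$\frac d{dr}\big(r|a|^2+2\langle a,\delta\rangle\big)=|a|^2-2\dot D .$$

Integrating and using (4.3), we obtain

$$r|a(r)|^2+2\langle a(r),\delta\rangle\le2\langle e,\delta\rangle+2|e|^2 .$$

Add $|\delta|^2$ and let $r\uparrow1$ to get (2.2).

If $g$ is block-separable, (4.2) decouples. In dimension one the flow preserves order, so $\Phi_y$ is the monotone rearrangement. If $g=0$, then $b_r=0$. ∎

For a scalar block, no differential equation needs to be solved. Let $G_y$ and $\mathsf N$ be the distribution functions of $P_y^g$ and $\mathcal N$. Then

$$R_y^g(x)=G_y^{-1}\Big(\mathsf N\big(-\omega\,\mathsf N^{-1}(G_y(x))+\sqrt{1-\omega^2}\,\eta\big)\Big).\tag{4.4}$$

For an interval constraint or an absolute value penalty, $G_y$ and its inverse are explicit in terms of $\mathsf N$ and $\mathsf N^{-1}$.

It remains to generate the noise $B^T\eta$, whose covariance is $I-A$. With the metric (2.1), this can be done exactly for least squares energies. In the original variables, let $A=S^TS$, and let $S_c$ consist of the columns of $S$ with color $c$. Take independent $\eta_1,\dots,\eta_{N_c}\sim\mathcal N$, with average $\bar\eta$. The vector with components

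$$\sqrt{N_c}\,S_c^T(\eta_c-\bar\eta),\qquad c=1,\dots,N_c,$$

has covariance $M-A$. Multiplying it by $M^{-1/2}$ gives the required noise. A general $A$ is treated in the next section.

## 5. Applications

We give three consequences of Theorem 3.7. Throughout, we work in exact arithmetic and count (4.4) as one scalar operation.

The first concerns coordinate-separable targets, stated in the original variables.

**Corollary 5.1.** *In (1.1), suppose that the blocks are scalar, $A\preceq\beta I$, and $F+g$ is $\alpha$-strongly convex, with $\kappa=\beta/\alpha\ge1$. Suppose that a point within distance $\sqrt{d/\alpha}$ of the minimizer of $F+g$ is given. For $0<\varepsilon<1$, a sample within total variation distance $\varepsilon$ of $\pi$ can be generated with*

$$O\Big(\sqrt{\kappa\log(2\kappa)}\;\log^2\frac{2\kappa d}{\varepsilon}\Big)$$

*products with $A$ and $O(d)$ further scalar operations per product.*

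*Proof.* Take $M=2\beta I$. After normalization, the condition number is $2\kappa$ and $A\preceq I/2$. The second moment of an $\alpha$-strongly log-concave law about its mode is at most $d/\alpha$, so $W_0^2\le8\kappa d$. By Corollary 3.8 and Pinsker's inequality,

$$n=O\big(\sqrt{\kappa\log(2\kappa)}\,\log(2\kappa d/\varepsilon)\big)$$

iterations give total variation error at most $\varepsilon/2$.

Replace $B=(I-A)^{1/2}$ in the noise by its Taylor polynomial of degree $p$. The error on each eigenvalue is at most $2^{-p}$, and the eigenvalues of $B$ are at least $2^{-1/2}$. The relative entropy between the approximate and exact noise sequences is therefore $O(nd4^{-p})$. By data processing and Pinsker's inequality, $p=O(\log(2nd/\varepsilon))$ changes the output law by at most $\varepsilon/2$ in total variation. Each iteration uses $p+1$ products. ∎

Already for Gaussian targets, every algorithm needs $\tilde\Omega(\min\{\sqrt\kappa,d\})$ products [13]. Corollary 5.1 is thus optimal up to logarithmic factors when $d\ge\sqrt\kappa$.

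In the other two applications the target already has the form (2.4), so no additional variable is introduced. If $\|B\|<1$, the identity

$$|u|^2+|v|^2-2\langle v,Bu\rangle=|v-Bu|^2+\langle u,(I-B^TB)u\rangle,$$

its symmetric counterpart, and (F1) show that both marginals satisfy $T(\kappa)$ with $\kappa=(1-\|B\|^2)^{-1}$.

*Probit regression.* Let $Z$ be the design matrix and $N(0,\Sigma)$ the prior for the coefficients $b$. The sampler of Albert and Chib [2] targets the density proportional to

$$\exp\big(-\tfrac12|v-Zb|^2-\tfrac12\langle b,\Sigma^{-1}b\rangle\big),$$

with $v$ restricted to an orthant. The substitution $u=(Z^TZ+\Sigma^{-1})^{1/2}b$ gives (2.4) with

$$\kappa=1+\|Z\Sigma Z^T\| .$$

The bound of Ascolani and Zanella [6] for the standard sampler is linear in this quantity. With overrelaxation, the halving time is $O(\sqrt{\kappa\log(2\kappa)})$ for every data set.

*Lattice fields.* Consider a real field $\phi$ on $\{1,\dots,\ell\}^D$, with zero boundary values and energy

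$$\tfrac12\sum_{i\sim j}(\phi_i-\phi_j)^2+\sum_ig_i(\phi_i).$$

The convex functions $g_i$ may include hard walls. After scaling $\phi$ by $\sqrt{2D}$, the red and black sites form the two factors of (2.4). The spectrum of the grid gives $1-\|B\|^2\ge4/(\ell+1)^2$. Red–black overrelaxation by (4.4) therefore has halving time $O(\ell\sqrt{\log(2\ell)})$ sweeps, uniformly in the $g_i$. Up to the logarithm, this is the scaling known for the Gaussian free field.

## 6. Conclusion

Pre-relaxation turns a parallel block update into an exact two-block Gibbs sampler, and overrelaxation accelerates that sampler for arbitrary convex block potentials. The bounds hold in relative entropy, from any starting point, and with constants independent of the dimension. For coordinate-separable targets, they determine the number of matrix–vector products up to logarithmic factors.

Several questions remain. The constants were not optimized, and we do not know whether the factor $\sqrt{\log\kappa}$ can be removed. The method needs the local transport maps, which is more than independent draws from the local distributions. For large nonseparable blocks, our results count evaluations of these maps, and we make no claim about their cost in gradient queries.

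## References

The recent preprints [11] and [20] are cited from memory. No proof depends on them.

1. S. L. Adler, Over-relaxation method for the Monte Carlo evaluation of the partition function for multiquadratic actions, *Phys. Rev. D*, 23 (1981).
2. J. H. Albert and S. Chib, Bayesian analysis of binary and polychotomous response data, *J. Amer. Statist. Assoc.*, 88 (1993).
3. J. M. Altschuler, S. Chewi, and M. S. Zhang, Shifted composition IV: toward ballistic acceleration for log-concave sampling, preprint, 2025.
4. L. Ambrosio, N. Gigli, and G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.
5. F. Ascolani, H. Lavenant, and G. Zanella, Entropy contraction of the Gibbs sampler under log-concavity, preprint, 2024.
6. F. Ascolani and G. Zanella, Mixing times of data-augmentation Gibbs samplers for high-dimensional probit regression, preprint, 2025.
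7. D. Bakry, I. Gentil, and M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.
8. A. Beck and M. Teboulle, A fast iterative shrinkage-thresholding algorithm for linear inverse problems, *SIAM J. Imaging Sci.*, 2 (2009).
9. H. J. Brascamp and E. H. Lieb, On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems, *J. Funct. Anal.*, 22 (1976).
10. Y. Cao, J. Lu, and L. Wang, On explicit $L^2$-convergence rate estimate for underdamped Langevin dynamics, *Arch. Ration. Mech. Anal.*, 247 (2023).
11. F. Chen, S. Chewi, J. Lu, and M. S. Zhang, Accelerated high-accuracy sampling from a warm start via the proximal bouncy particle sampler, preprint, 2026.
12. Y. Chen, S. Chewi, A. Salim, and A. Wibisono, Improved analysis for a proximal algorithm for sampling, *COLT*, 2022.
13. S. Chewi, J. de Dios Pont, J. Li, C. Lu, and S. Narayanan, Query lower bounds for log-concave sampling, *FOCS*, 2023.
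14. A. Eberle and F. Lörler, Non-reversible lifts of reversible diffusion processes and relaxation times, *Probab. Theory Related Fields*, 2024.
15. C. Fox and A. Parker, Accelerated Gibbs sampling of normal distributions using matrix splittings and polynomials, *Bernoulli*, 23 (2017).
16. N. Gozlan and C. Léonard, Transport inequalities. A survey, *Markov Process. Related Fields*, 16 (2010).
17. Y.-H. Kim and E. Milman, A generalization of Caffarelli's contraction theorem via (reverse) heat flow, *Math. Ann.*, 354 (2012).
18. C.-O. Lee and J. Park, Fast nonoverlapping block Jacobi method for the dual Rudin–Osher–Fatemi model, arXiv:1908.01327, 2019.
19. Y. T. Lee, R. Shen, and K. Tian, Structured logconcave sampling with a restricted Gaussian oracle, *COLT*, 2021.
20. J. Lu, A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics, preprint, 2026.
21. Y. Marnissi, E. Chouzenoux, A. Benazza-Benyahia, and J.-C. Pesquet, An auxiliary variable method for Markov chain Monte Carlo algorithms in high dimension, *Entropy*, 20 (2018).
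22. J. Martens and I. Sutskever, Parallelizable sampling of Markov random fields, *AISTATS*, 2010.
23. R. M. Neal, Suppressing random walks in Markov chain Monte Carlo using ordered overrelaxation, in *Learning in Graphical Models*, Kluwer, 1998.
24. F.-Y. Wang, Logarithmic Sobolev inequalities on noncompact Riemannian manifolds, *Probab. Theory Related Fields*, 109 (1997).
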